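\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fz}{\mathfrak z}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On the Greene--Krantz conjecture for convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Greene--Krantz conjecture, in every dimension, for the
smoothly bounded convex domains whose boundary contains no analytic disc.
If the automorphism group of such a domain is noncompact, then the boundary
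is of finite type and the domain is biholomorphic to a polynomial ellipsoid.
Nothing is assumed about the way the orbits approach the boundary. It is
enough that no disc consist of orbit accumulation points.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\CC^n$ be a bounded domain. A point of $\partial\Omega$
at which some orbit of $\operatorname{Aut}(\Omega)$ accumulates is called an
\emph{orbit accumulation point}. These points form the \emph{limit set}
$\cL$, which is nonempty exactly when the group is noncompact. The model for
all that is known about them is the following theorem.

\begin{thm}[Wong (\cite{Wong} 1977), Rosay (\cite{Rosay} 1979)]
If $\partial\Omega$ is $\mathcal C^2$ and strongly pseudoconvex near a point
of $\cL$, then $\Omega$ is biholomorphic to the ball.
\end{thm}

Strong pseudoconvexity cannot be dropped, as $\{|z|^{2m}+|w|^2<1\}$ shows.
More generally, the group is noncompact for every bounded \emph{polynomial
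ellipsoid}
$$
\Big\{(z,w)\in\CC^{n-1}\times\CC\colon
|w|^2+\sum c_{\alpha\beta}z^\alpha\bar z^\beta<1\Big\},
$$
where the sum is real-valued and runs over the multi-indices with
$\sum\alpha_j/m_j=\sum\beta_j/m_j=1$, for fixed positive integers $m_j$.
Among the convex domains of finite type there are no other examples.

\begin{thm}[Bedford-Pinchuk (\cite{BP} 1994)]
A smoothly bounded convex domain of finite type with noncompact automorphism
group is biholomorphic to a polynomial ellipsoid.
\end{thm}

The hypothesis of finite type is expected to be superfluous:
\medskip

\begin{quote}
\textbf{Conjecture} (Greene-Krantz \cite{GK}).
\emph{Every orbit accumulation point of a smoothly bounded pseudoconvex
domain is of finite type.}
\end{quote}
\medskip

For convex domains, Lee, Thomas and Wong \cite{LTW} excluded analytic discs
through an orbit accumulation point when the approach is non-tangential, and
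Hamann and Wong studied the same question in $\CC^2$. Krantz \cite{Krantz}
treats the conjecture for convex domains in $\CC^2$ by subelliptic
estimates. In general dimension, the strongest results we know are due to
Zimmer \cite{Z}. He proved the conjecture for convex domains under uniform
non-tangential convergence, and he obtained the next theorem. A
\emph{complex face} is the intersection of $\partial\Omega$ with a complex
tangent hyperplane.

\begin{thm}[Zimmer (\cite{Z} 2017)]\label{zimmer}
Let $\Omega$ be a bounded convex domain with $\mathcal C^\infty$ boundary.
If $\cL$ meets two different complex faces, then $\partial\Omega$ is of
finite type and $\Omega$ is biholomorphic to a polynomial ellipsoid.
\end{thm}

This is the main theorem of \cite{Z} together with its proof, which
establishes finite type and then applies \cite{BP}. It leaves out the
parabolic case, in which all orbits run into a single face, possibly
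tangentially. To our knowledge this case has been open for $n\ge3$, even for
strictly convex domains with just one point of infinite type. We state our
answer here in its simplest form. The full statement is in Section 2.3.

\begin{thm}\label{simple}
Let $\Omega\subset\CC^n$ be a bounded convex domain with $\mathcal C^\infty$
boundary and noncompact automorphism group. If $\partial\Omega$ contains no
nonconstant analytic disc, for instance if $\Omega$ is strictly convex, then
$\partial\Omega$ is of finite type and $\Omega$ is biholomorphic to a
polynomial ellipsoid.
\end{thm}

The proof has a loose parallel in the generalization of Forelli's theorem by
Joo, Kim and Schmalz \cite{JKS}. They consider a holomorphic vector field
whose integral curves all end at one point, and they combine two kinds of
information: the Taylor expansion at that point, and one-variable estimates
along the curves, whose parameter domains are close to half-planes. In the
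parabolic case the automorphism group supplies holomorphic vector fields
whose integral curves are half-planes, all ending in one face. The Taylor
expansion of the boundary then forces the orbits to be large (Section 3),
while the estimates along the curves limit what the group can do to these
fields (Section 4). The two conclusions turn out to be incompatible.

\section{Complex faces, Translation fields and Main Theorem}

\subsection{Complex faces}
From now on $\Omega$ is a bounded convex domain with $\mathcal C^2$
boundary, $G=\operatorname{Aut}(\Omega)$ is noncompact, and $o\in\Omega$ is
fixed. The constants implied by $\lesssim$ and $\asymp$ depend only on
$\Omega$ and $o$. Euclidean and operator norms are written $\|\cdot\|$.

The Kobayashi length $|\cdot|$ of a vector and the Kobayashi distance $K$
are normalized so that $|\partial/\partial w|=1/\Im w$ on the upper
half-plane $\HH$. We put $E=e^K$. On $\HH$,
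\begin{equation}\label{half}
\frac{|a-\bar b|^2}{4\Im a\,\Im b}\le E_\HH(a,b)\le
\frac{|a-\bar b|^2}{\Im a\,\Im b},\qquad
E_\HH(a,b)\ge\max\Big(\frac{|a|}{|b|},\frac{\Im a}{\Im b}\Big).
\end{equation}
The space $(\Omega,K)$ is complete and geodesic, and $G$ is a Lie group
acting properly on it.

Let $\delta$ be the Euclidean distance to $\partial\Omega$. Fix a convex
defining function $\varrho\in\mathcal C^2(\CC^n)$ which has bounded real
Hessian $S$ and equals the signed distance near $\partial\Omega$. (Compose
the signed distance with a suitable convex function.) For
$x\in\overline\Omega$ near the boundary, put
$$
\nu_x=-\nabla\varrho(x),\qquad \eta_x=-i\nu_x,\qquad
\ell_x(z)=i\delta(x)-2i\,\partial\varrho_x(z-x).
$$
Then $\ell_x=\ell_\xi$ for the boundary point $\xi$ nearest to $x$, and
$\ell_x$ maps $\Omega$ into $\HH$. Also $\ell_x(x)=i\delta(x)$ and
$d\ell_x(\eta_x)=1$. The complex face of $\xi$ is
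$\partial\Omega\cap\{\ell_\xi=0\}$. All its points have the same function
$\ell_\xi$, so different faces are disjoint.

Interior tangent balls give a constant $C_0$ such that, for
$\xi\in\partial\Omega$,
\begin{equation}\label{ball}
\Im\zeta>C_0|\zeta|^2\ \Longrightarrow\ \xi+\zeta\eta_\xi\in\Omega,\quad
\delta(\xi+\zeta\eta_\xi)\ge\Im\zeta-C_0|\zeta|^2 .
\end{equation}
From these discs and the functions $\ell_x$ one gets the standard estimate
\begin{equation}\label{depth}
E(o,x)\asymp1/\delta(x).
\end{equation}
The following lemma is a form of an argument in \cite{Z}.

\begin{lem}\label{two}
If $\max(|\ell_x|,|\ell_y|)\ge s>\max(\delta(x),\delta(y))$ on $\Omega$,
then $E(x,y)\ge s^2/(\delta(x)\delta(y))$.
\end{lem}

\begin{proof}
The function $|\ell_x|-|\ell_y|$ is negative at $x$ and positive at $y$. So
a geodesic from $x$ to $y$ contains a point $m$ with
$|\ell_x(m)|=|\ell_y(m)|\ge s$. By \eqref{half}, $E(x,m)\ge s/\delta(x)$ and
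$E(m,y)\ge s/\delta(y)$.
\end{proof}

\subsection{Translation fields}
We identify the Lie algebra of $G$ with the space of holomorphic vector
fields on $\Omega$ that are complete in real time.

\begin{defn}
Such a field $X$ is a \emph{translation field} if:
\begin{itemize}
\item[(1)] its flow $e^{\zeta X}$ is defined on all of $\Omega$ whenever
$\Im\zeta\ge0$;
\item[(2)] for every $x\in\Omega$ there is a holomorphic function
$w\colon\Omega\to\HH$ with $Xw\equiv1$ and $\Im w(x)=1/|X(x)|$.
\end{itemize}
We call $h_X=1/|X|$ its \emph{height}. The set of translation fields is
denoted by $\cT$, and the subset with $|X(o)|=1$ by $\cT_1$.
\end{defn}

By the Schwarz lemma, $h_X$ is the minimum of $\Im w$ over all holomorphic
$w\colon\Omega\to\HH$ with $Xw\equiv1$. Hence
\begin{equation}\label{height}
h_X(e^{\zeta X}x)=h_X(x)+\Im\zeta,\qquad h_X(x)\le E(x,y)\,h_X(y).
\end{equation}

\begin{lem}\label{flow}
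The set $\cT_1$ is compact. For $X\in\cT_1$, $t\in\RR$ and $z\in\Omega$,
\begin{equation}\label{ultra}
E(o,e^{tX}o)\asymp1+t^2,\qquad
E(e^{tX}o,z)\lesssim E(o,z)+\frac{t^2}{h_X(z)}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{height}, $\cT_1$ is bounded, and its limits vanish nowhere.
Condition (2) passes to limits by Montel's theorem. So does (1), because the
curve $y\mapsto e^{iyX}x$, $y\ge0$, has Kobayashi speed at most $|X(x)|$.

Let $h=h_X(z)$. The bound on the speed in \eqref{height} gives
$E(z,e^{ihX}z)\le2$ and $E(e^{tX}o,e^{(t+i)X}o)\le2$. The flow is a
holomorphic map $\HH\times\Omega\to\Omega$, and the Kobayashi distance of a
product is the maximum of those of the factors. Therefore
$$
E(e^{(t+i)X}o,e^{ihX}z)\le\max\big(E(o,z),E_\HH(t+i,ih)\big).
$$
Now $E_\HH(t+i,ih)\le t^2/h+h+2+1/h$, and $h^{\pm1}\le E(o,z)$. This proves
the second estimate. The case $z=o$ is the upper bound in the first one, and
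the lower bound comes from the function $w$ attached to $o$.
\end{proof}

The group $G$ acts on $\cT$ by pull-back, and $|(g^*X)(o)|=|X(go)|$. Let
$\fz$ be the real linear span of $\cT$, with a fixed inner product. We
regard $g^*$ as an operator on $\fz$. Since $\cT_1$ is compact and spans
$\fz$,
\begin{equation}\label{norm}
\|g^*\|\asymp\max_{X\in\cT_1}|X(go)|\le E(o,go).
\end{equation}

Translation fields are produced by affine rescaling. Convergence of convex
domains is meant in the local Hausdorff sense.

\begin{thm}[Frankel \cite{F1,F2}; see also \cite{Z2}]\label{frankel}
\leavevmode
\begin{itemize}
\item[(1)] For any $x_k\in\Omega$ there are $B_k\in GL_n(\CC)$ such that a
subsequence of $B_k^{-1}(\Omega-x_k)$ converges to a convex domain which
contains $0$ and contains no complex line.
\item[(2)] Let convex domains $\Omega_k$ converge to a convex domain
$\Omega'$ containing no complex line. Let $F_k\colon\Omega\to\Omega_k$ be
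biholomorphic, with $y_k\to y\in\Omega$ and $F_k(y_k)\to y'\in\Omega'$. Then
a subsequence of $F_k$ converges to a biholomorphism $\Omega\to\Omega'$.
\end{itemize}
\end{thm}

That the limit carries a one-parameter group of translations is well known
(\cite{F1}, \cite{Kim}). We need this with an estimate.

\begin{lem}\label{exist}
Let $g_k\in G$ and $g_ko\to\partial\Omega$. After passing to a subsequence,
there is $V\in\cT$ with $1\le|V(o)|\le2$ and
$$
|V(z)|\ge\limsup_{k\to\infty}\frac{\delta(g_ko)}{\delta(g_kz)}
\qquad(z\in\Omega).
$$
\end{lem}

\begin{proof}
Let $x_k=g_ko\to p$, and abbreviate $\delta(x_k),\ell_{x_k},\eta_{x_k}$ to
$\delta_k,\ell_k,\eta_k$. By Theorem \ref{frankel} we may assume that
$\Omega_k=B_k^{-1}(\Omega-x_k)$ converges to $\Omega'$, and that the maps
$B_k^{-1}(g_k-x_k)$ converge to a biholomorphism
$\Psi\colon\Omega\to\Omega'$ with $\Psi(o)=0$. The vector $\delta_k\eta_k$
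has Kobayashi length between $1$ and $2$ at $x_k$. So we may also assume
that
$$
e_k:=B_k^{-1}(\delta_k\eta_k)\to e\ne0 .
$$
By \eqref{ball}, $\zeta e\in\overline{\Omega'}$ whenever $\Im\zeta>-1$.
Convexity gives $\Omega'+\zeta e\subset\Omega'$ for $\Im\zeta\ge0$. Thus the
constant field $e$ satisfies (1).

Given $x\in\Omega'$, there is $y>0$ with $x-iye\in\partial\Omega'$, since
$\Omega'$ contains no complex line. A supporting hyperplane at that point
has the form $\{\Im w=0\}$, where $w$ is complex affine, $dw(e)=1$ and
$\Im w>0$ on $\Omega'$. The slice of $\Omega'$ through $x$ in the direction
$e$ is a half-plane, so $|e|=1/y=1/\Im w(x)$ at $x$. This is (2). Hence
$V=\Psi^*e$ belongs to $\cT$.

Finally, $|V(z)|$ is the limit of the lengths of $\delta_k\eta_k$ at $g_kz$.
These are at least $\delta_k|d\ell_{g_kz}(\eta_k)|/\delta(g_kz)$. Since
$|\ell_k(g_kz)|\le\delta_kE(o,z)$, the points $g_kz$ tend to the face of
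$p$. So $d\ell_{g_kz}(\eta_k)\to1$.
\end{proof}

\subsection{Statement of Main Theorem}

\begin{thm}\label{main}
Let $\Omega\subset\CC^n$ be a bounded convex domain with $\mathcal C^2$
boundary and noncompact automorphism group. Suppose that $\cL$ contains no
nonconstant analytic disc, or that $n=2$. Then $\cL$ meets at least two
complex faces.

If moreover the boundary is $\mathcal C^\infty$, then it is of finite type,
and $\Omega$ is biholomorphic to a polynomial ellipsoid.
\end{thm}

The second assertion follows from the first and Theorem \ref{zimmer}, and it
contains Theorem \ref{simple}. The remaining sections prove the first.

\section{A Taylor expansion analysis}

At depth $\delta$, a Euclidean displacement of size $\sqrt\delta$ along the
boundary can be very long in the Kobayashi metric. We show that it does not
change the rescaled shape of the domain, and therefore cannot lead away from
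an orbit.

\begin{prop}\label{shadow}
Let $g_k\in G$ and $x_k=g_ko\to p\in\partial\Omega$, and put
$\delta_k=\delta(x_k)$. Let $\tau_k$ be vectors with
$d\varrho_{x_k}(\tau_k)=0$. Assume one of the following:
\begin{itemize}
\item[(i)] $\|\tau_k\|=o(\sqrt{\delta_k})$;
\item[(ii)] $\|\tau_k\|=O(\sqrt{\delta_k})$, and $g_k$ converges to a
constant map.
\end{itemize}
Put $c_k=S_{x_k}(\tau_k,\tau_k)/(2\delta_k)$ and
$x_k(\sigma)=x_k+\sigma\tau_k+\sigma^2c_k\delta_k\nu_{x_k}$. Then,
uniformly for $0\le\sigma\le1$,
$$
\delta(x_k(\sigma))/\delta_k\to1,\qquad K(x_k(\sigma),Go)\to0 .
$$
\end{prop}

\begin{proof}
The first assertion is Taylor's formula. Suppose that the second fails. By
continuity in $\sigma$, there are $\epsilon>0$ and $\sigma_k$ such that
$K(x_k(\sigma_k),Go)=\epsilon$ along a subsequence. Replacing $\tau_k$ by
$\sigma_k\tau_k$, we may assume $\sigma_k=1$. We pass to subsequences
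freely, let $c_k\to c$, and keep the notation of the proof of Lemma
\ref{exist}. In case (ii) we have $B_k\to0$, because $dg_k(o)\to0$ while
$B_k^{-1}dg_k(o)$ has an invertible limit.
\medskip

\noindent\textbf{Claim.} \emph{The domains
$\Omega_k'=B_k^{-1}(\Omega-x_k-\tau_k)$ converge to $A(\Omega')$, where $A$
is an invertible complex affine map with $A(0)=ice$.}
\medskip

The function $\varrho_k=\varrho+\Im\ell_k$ is convex and nonnegative, and it
vanishes at $x_k$. Its Hessian is $S$, which is bounded. Hence
$\|\nabla\varrho_k\|^2\lesssim\varrho_k$, so that
\begin{equation}\label{lip}
\sqrt{\varrho_k}\ \text{ is Lipschitz on $\CC^n$, uniformly in $k$.}
\end{equation}
For $z\in\CC^n$ and $\sigma\in\RR$ define
$$
H_k(z,\sigma)=\frac{\varrho_k(x_k+B_kz+\sigma\tau_k)}{\delta_k},\qquad
w_k(z)=\frac{\ell_k(x_k+B_kz)}{\delta_k}.
$$
Then
$$
\Omega_k=\{H_k(\cdot,0)<\Im w_k\},\qquad
\Omega_k'=\{H_k(\cdot,1)<\Im w_k\}.
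$$
The affine functions $w_k$ map $\Omega_k$ into $\HH$, with $w_k(0)=i$ and
$dw_k(e_k)=1$. So we may assume that $w_k\to w$, where $dw(e)=1$.

By \eqref{lip}, a bounded change of $\sigma$ changes $\sqrt{H_k}$ by $O(1)$,
and adding a bounded multiple of $e_k$ to $z$ changes it by
$O(\sqrt{\delta_k})$. Let $\mathcal B=\Omega'+\CC e$. If $z\in\mathcal B$,
then $z+iye\in\Omega'$ for large $y$. It follows that the convex functions
$H_k$ are locally bounded on $\mathcal B\times\RR$. We may assume that they
converge there, locally uniformly, to a convex function $H$, which is
invariant under $z\mapsto z+\zeta e$.

If instead $z\notin\overline{\mathcal B}$, then $H_k(z,\sigma)\to\infty$.
Otherwise $z+iye_k\in\Omega_k$ for some fixed $y$ and infinitely many $k$,
which would put $z$ in $\overline{\mathcal B}$. Consequently $\Omega_k$ and
$\Omega'_k$ converge to
$$
\Omega'=\{z\in\mathcal B\colon H(z,0)<\Im w\}\quad\text{and}\quad
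\Omega''=\{z\in\mathcal B\colon H(z,1)<\Im w\}.
$$

Now
$$
\partial_\sigma^2H_k(z,\sigma)
=\delta_k^{-1}S_{x_k+B_kz+\sigma\tau_k}(\tau_k,\tau_k)\longrightarrow2c
$$
locally uniformly. In case (i) this holds with $c=0$. In case (ii) it holds
because $B_k\to0$ and $S$ is continuous. Therefore
\begin{equation}\label{taylor}
H(z,\sigma)=H(z,0)+\sigma Q(z)+c\sigma^2
\end{equation}
for some function $Q$, and $Q(0)=0$ since $\nabla\varrho_k(x_k)=0$. The left
side of \eqref{taylor} is convex in $z$ for every real $\sigma$. Dividing
$H(z,0)+\sigma Q(z)$ by $|\sigma|$ and letting $\sigma\to\pm\infty$, we see
that both $Q$ and $-Q$ are convex. So $Q$ is real linear, and it vanishes on
$\CC e$. Write $Q=\Im q$ with $q$ complex linear; then $q(e)=0$. The map
$A(z)=z+(q(z)+ic)e$ takes $\Omega'$ onto $\Omega''$. This proves the Claim.
\medskip

Choose $\gamma_k\in G$ such that $y_k=\gamma_k^{-1}x_k(1)$ is at distance
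$\epsilon$ from $o$. We may assume $y_k\to y$, and then $K(y,Go)=\epsilon$.
The biholomorphisms $B_k^{-1}(\gamma_k-x_k-\tau_k)\colon\Omega\to\Omega'_k$
send $y_k$ to $ic_ke_k$. By the Claim and Theorem \ref{frankel}, they
subconverge to a biholomorphism $\Phi\colon\Omega\to\Omega''$ with
$\Phi(y)=ice$. Then $\Phi^{-1}\circ A\circ\Psi$ is an automorphism taking
$o$ to $y$, a contradiction.
\end{proof}

\section{A growth theorem}

Throughout this section we assume that \emph{$\cL$ is contained in a single
complex face $\cF$}. Let $W=\ell_\xi$ and $\eta=\eta_\xi$ for $\xi\in\cF$,
and put
$$
f=-1/W\colon\Omega\to\HH .
$$
We begin with a version of Julia's lemma (compare \cite{Abate}). Its last
part bounds $f$ from below along the integral curves of all translation
fields at once.

\begin{lem}\label{julia}
Let $y_k\in Go$ tend to the boundary, and put
$b(z)=\liminf E(z,y_k)/E(o,y_k)$. Then:
\begin{itemize}
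\item[(1)] $\Im f\gtrsim1/b$ on $\Omega$;
\item[(2)] a set $\{b\le C\}$ accumulates on $\partial\Omega$ only at points
of $\cF$.
\end{itemize}
Moreover,
\begin{equation}\label{J}
\Im f\gtrsim h_X\qquad\text{for every }X\in\cT_1 .
\end{equation}
\end{lem}

\begin{proof}
By assumption $\ell_{y_k}\to W$. By \eqref{half} and \eqref{depth},
$$
\frac{E(z,y_k)}{E(o,y_k)}\gtrsim
\delta(y_k)\,E_\HH\big(\ell_{y_k}(z),i\delta(y_k)\big)\ge
\frac{|\ell_{y_k}(z)|^2}{4\Im\ell_{y_k}(z)}\longrightarrow\frac1{4\Im f(z)}.
$$
This is (1). If $\xi\in\partial\Omega\setminus\cF$, then $\ell_\xi$ and $W$
have no common zero on $\overline\Omega$. Lemma \ref{two} then gives $c>0$
such that $b(z)\ge c/\delta(z)$ for $z$ near $\xi$, which proves (2). For
\eqref{J} take $y_k=e^{kX}o$. Then $b\lesssim1/h_X$ by \eqref{ultra}, and
(1) applies.
\end{proof}

\begin{prop}\label{growth}
For every $g\in G$, the operator $g^*$ on $\fz$ has spectral radius $1$.
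\end{prop}

\begin{proof}
By submultiplicativity, the limit $\lambda(g)=\lim E(o,g^ko)^{1/k}\ge1$
exists. Clearly $\lambda(g^{-1})=\lambda(g)$.
\medskip

\noindent\textbf{Claim 1.} \emph{If $\lambda=\lambda(g)>1$, then there is
$V\in\cT$ with $1\le|V(o)|\le2$ such that, for all $j\ge0$,}
$$
|V(g^jo)|\gtrsim\lambda^j,\qquad |W(g^jo)|\lesssim\lambda^{-j}.
$$

We use a device of Karlsson \cite{Karlsson}. For $1<\mu<\lambda$, the
numbers $a_m=\mu^{-m}E(o,g^mo)$ tend to infinity. So there are arbitrarily
large $m$ with $a_{m+j}\ge a_m$ for all $j\ge0$, and arbitrarily large $m'$
with $a_{m'-j}\le a_{m'}$ for $0\le j\le m'$. Letting $\mu\to\lambda$, we
obtain sequences $m_k,m_k'\to\infty$ such that
$$
\liminf_{k}\frac{E(o,g^{m_k+j}o)}{E(o,g^{m_k}o)}\ge\lambda^j,\qquad
\limsup_{k}\frac{E(g^jo,g^{m'_k}o)}{E(o,g^{m'_k}o)}\le\lambda^{-j}.
$$
The first estimate of the Claim follows from Lemma \ref{exist} and
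\eqref{depth}. The second follows from Lemma \ref{julia}(1), since
$|W|\le1/\Im f$.
\medskip

\noindent\textbf{Claim 2.} \emph{Both $g^*$ and its inverse have spectral
radius $\lambda(g)$.}
\medskip

By \eqref{norm}, both radii are at most $\lambda(g)$. If $\lambda(g)=1$,
this forces equality. If $\lambda(g)>1$, equality follows from Claim 1,
applied to $g$ and to $g^{-1}$.
\medskip

It remains to exclude $\lambda=\lambda(g)>1$. Suppose it holds, and take $V$
from Claim 1. Let $x=g^ko$, with $k\to\infty$ along a subsequence on which
these points converge. Then $\delta:=\delta(x)=\lambda^{-k+o(k)}$, so
\begin{equation}\label{start}
h_V(x)\le\delta^{1-o(1)},\qquad |W(x)|\le\delta^{1-o(1)}.
\end{equation}
Put
$$
d=\dim\fz,\qquad \kappa=\frac1{4d},\qquad s=\delta^{(1+\kappa)/2}.
$$
Thus $\delta=o(s)$ and $s^2=o(\delta)$.

Choose $w\colon\Omega\to\HH$ with $Vw\equiv1$ and $\Im w(x)=h_V(x)$. Let
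$\xi$ be the boundary point nearest to $x$. By \eqref{ball}, the function
$u(\zeta)=\Im w(\xi+\zeta\eta_x)$ is positive and harmonic on the disc
$\Im\zeta>C_0|\zeta|^2$. Harnack's inequality gives
$u(2i\delta)\lesssim u(i\delta)=h_V(x)$. For large $k$, this disc contains
the closure of the half-disc $\{|\zeta-i\delta|<4s,\ \Im\zeta>\delta\}$. In
the half-disc, the segment $[s,2s]+i\delta$ has harmonic measure
$\gtrsim\delta/s$ at $2i\delta$. Hence there is $\sigma\in[s,2s]$ for which
the point $x'=x+\sigma\eta_x$ satisfies
\begin{equation}\label{low}
h_V(x')\le u(\sigma+i\delta)\lesssim\frac s\delta\,h_V(x)
\le\delta^{1/2}\qquad(k\text{ large}).
\end{equation}

Next we bound all heights at $x'$. Both points $x\pm\sigma\eta_x$ lie in
$\Omega$, and $\Im W$ is affine and positive on $\Omega$. So
$\Im W(x')\le2\Im W(x)$. Since $\eta_x\to\eta$, \eqref{start} also gives
$|W(x')|\ge s/2$ for large $k$. By \eqref{J},
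\begin{equation}\label{all}
h_X(x')\lesssim\frac{\Im W(x')}{|W(x')|^2}\le\delta^{-\kappa-o(1)}
\qquad\text{for every }X\in\cT_1 .
\end{equation}

Apply Proposition \ref{shadow}(i) with $\tau_k=\sigma\eta_x$. Here
$c_k\to0$, so there is $\gamma=\gamma_k\in G$ with $K(\gamma o,x')\to0$. By
\eqref{height} and \eqref{low},
$$
\|\gamma^*\|\gtrsim\delta^{-1/2}.
$$
On the other hand, \eqref{all} shows that
$|X(o)|\le\delta^{-\kappa-o(1)}|(\gamma^*X)(o)|$ for all $X\in\cT$. As
$\gamma^*$ permutes $\cT$, it follows from \eqref{norm} that
$\|(\gamma^*)^{-1}\|\le\delta^{-\kappa-o(1)}$. By Claim 2, the spectral
radius of $\gamma^*$ has the same bound. Therefore
$$
\|\gamma^*\|\le|\det\gamma^*|\,\|(\gamma^*)^{-1}\|^{d-1}
\le\delta^{-(2d-1)\kappa-o(1)} .
$$
Since $(2d-1)\kappa<1/2$, the two estimates contradict each other for large
$k$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Suppose, toward a contradiction, that $\cL$ lies in a single face $\cF$. We
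keep the notation of Section 4. A \emph{limit map} of $U\in\cT$ is a locally
uniform limit of $e^{t_kU}$, where the $t_k$ are real and $|t_k|\to\infty$.
Limit maps exist by Montel's theorem, and by \eqref{ultra} their values lie
in $\cL$.

\subsection{A field without constant limit maps}

\begin{prop}\label{expand}
If $U\in\cT_1$ has a constant limit map, then $\sup_{g\in G}|U(go)|=\infty$.
\end{prop}

\begin{proof}
Let $e^{t_kU}$ converge to the constant $p$. Write $x=e^{t_kU}o$ and
$\delta=\delta(x)$. Then $\delta\asymp t_k^{-2}$ by \eqref{depth} and
\eqref{ultra}.

Let $N=\ker d\ell_p$ be the complex tangent space at $p$. The form $S_p$ is
positive semidefinite, so $S_p(a,a)$ attains its minimum on $\eta_p+N$ at
some vector $a$. Then
$$
d\ell_p(a)=1,\qquad d\varrho_p(a)=0,\qquad S_p(a,N)=0 .
$$
Let $\alpha$ be the complex linear form with $2\Re\alpha=S_p(a,\cdot)$. It
vanishes on $N$, so it is a multiple of $d\ell_p$.

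Fix $R>0$ and put $s=R\sqrt\delta$. Let $\tau_k$ be the orthogonal
projection of $sa$ onto $\ker d\varrho_x$, and let $x'=x_k(1)$ be the point
given by Proposition \ref{shadow}(ii). Then $x'-x=sa+o(s)$ and
$\delta(x')/\delta\to1$. Uniformly for $z\in\Omega$,
\begin{align*}
\ell_{x'}(z)-\ell_x(z)
&=i(\delta(x')-\delta)+2i\,\partial\varrho_{x'}(x'-x)
-2i(\partial\varrho_{x'}-\partial\varrho_x)(z-x)\\
&=-s-2is\,\alpha(z-x)+o(s).
\end{align*}
If $|\ell_x(z)|\le s/3$, then $d\ell_p(z-x)=o(1)$ and hence
$\alpha(z-x)=o(1)$. In that case $|\ell_{x'}(z)|\ge s/3$ for large $k$. So
Lemma \ref{two} applies and gives
$$
E(x,x')\ge\frac{R^2}{10\,\delta}\qquad(k\text{ large}).
$$
The estimate \eqref{ultra} along the flow of $U$ gives an upper bound:
$$
E(x,x')\lesssim E(o,x')+t_k^2\,|U(x')|\lesssim\frac{1+|U(x')|}{\delta}.
$$
Thus $1+|U(x')|\gtrsim R^2$ for large $k$, with a constant independent of
$R$. Since $K(x',Go)\to0$ and $R$ is arbitrary, \eqref{height} completes the
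proof.
\end{proof}

We use the theorem of Berger and Wang \cite{BW}: for a finite set of
matrices, the upper limit as $m\to\infty$ of the $m$-th root of the largest
norm of a product of length $m$ is unchanged when the norm is replaced by
the spectral radius.

Assume that every $U\in\cT_1$ has a constant limit map. The set $\cT_1$ is
nonempty and compact. By Proposition \ref{expand}, there is then a finite
set $\Sigma\subset G$ such that every $U\in\cT$ satisfies
$|(g^*U)(o)|>2|U(o)|$ for some $g\in\Sigma$. Iterating, we find for each $m$
a product of $m$ operators $g^*$, $g\in\Sigma$, with norm $\gtrsim2^m$. By
the theorem just quoted, some such product has spectral radius greater than
$1$. This contradicts Proposition \ref{growth}.

Hence \emph{there is $U\in\cT_1$ all of whose limit maps are nonconstant}. A
nonconstant limit map restricts to a nonconstant analytic disc in $\cL$.
This proves Theorem \ref{main} when $\cL$ contains no such disc.

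\subsection{The case of dimension two}
Let $n=2$, let $U$ be as above, and write $u_t=e^{tU}$. Consider $f$ along
an integral curve:
$$
F(\zeta)=f(e^{\zeta U}o),\qquad \Im\zeta\ge0 .
$$
By \eqref{half}, \eqref{height} and \eqref{ultra}, $F$ has polynomial
growth. By \eqref{J}, $\Im F(iy)\gtrsim y$. If $F(t)=o(|t|)$ on the real
axis, then the Phragm\'en--Lindel\"of principle, applied to
$F(\zeta)/(\zeta+i)$, would give $F(iy)=o(y)$. So there are real $t_k$ with
$|t_k|\to\infty$ such that the points $x_k=u_{t_k}o$ satisfy
$$
W_k:=W(x_k)=O(1/|t_k|)=O(\sqrt{\delta_k}),\qquad \delta_k=\delta(x_k).
$$

We may assume that $u_{t_k}\to\varphi$. This map is nonconstant, and its
values lie in the convex subset $\cF$ of the complex line $\{W=0\}$. By the
open mapping theorem, they lie in the relative interior $D$ of $\cF$. Write
$x_k=q_k+W_k\eta$ with $W(q_k)=0$. Then $q_k\to\varphi(o)\in D$, and
\eqref{ball} yields $\Im W_k=O(\delta_k)$.

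Put $\zeta_k=W_k+iC\delta_k$. If $C$ is a large constant, then by
\eqref{ball} the discs $D+\zeta_k\eta$ lie in $\Omega$, and
$\delta\ge\delta_k$ on them. The function $\delta$ is concave on $\Omega$,
so $\delta\ge\delta_k$ on the segment from $x_k$ to $q_k+\zeta_k\eta$. These
two points are therefore at bounded Kobayashi distance. It follows that the
maps
$$
\psi_k(q)=u_{-t_k}(q+\zeta_k\eta)
$$
subconverge to a holomorphic map $\psi\colon D\to\Omega$. Since
$\varphi\circ\psi=\mathrm{id}_D$, the map $\psi$ is proper.

Let $y_k=u_{-t_k}o$. For all $q\in D$,
$$
E(\psi_k(q),y_k)=E(q+\zeta_k\eta,o)\lesssim1/\delta_k\lesssim E(o,y_k).
$$
So the function $b$ of Lemma \ref{julia} is bounded on $\psi(D)$. By part
(2) of that lemma, $W\circ\psi$ tends to $0$ at $\partial D$. The maximum
principle gives $W\circ\psi\equiv0$, which is impossible because $\Im W>0$
on $\Omega$. Theorem \ref{main} is proved. \hfill$\Box$

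\begin{rem}
The absence of discs serves only to make the limit maps constant. In Section
3 this gives $B_k\to0$, so that the coefficient of $\sigma^2$ in
\eqref{taylor} does not depend on $z$. Derivatives of the boundary of order
higher than two enter only through Theorem \ref{zimmer}. In view of
\cite{Krantz}, we claim no priority for the conjecture in $\CC^2$. Section
5.2 is independent of that paper, and it needs only a $\mathcal C^2$
boundary.
\end{rem}

\begin{rem}
The conjecture is not settled here for all convex domains. Theorem
\ref{main} shows that it holds for a smoothly bounded convex domain if and
only if the limit set contains no analytic disc. We have not excluded such
discs when $n\ge3$. The argument of Section 5.2 does not extend as it
stands, because the points $q_k$ need no longer lie in the face.
\end{rem}

\end{document}
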